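\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{tikz}
\usetikzlibrary{cd}

\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\cs}{\ensuremath{C^{*}}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\wt}{wt}
\let\phi\varphi
\let\epsilon\varepsilon
\renewcommand{\labelenumi}{\textnormal{(\alph{enumi})}}

\begin{document}

\begin{abstract}
  We construct an infinite torsion-free group $G$ with property~(T)
  and a twist over $G$ whose full $C^*$-algebra is simple. The full
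  and reduced $C^*$-algebras of this twist therefore coincide although
  $G$ is not amenable, so Hulanicki's theorem fails for twisted
  discrete groups. More generally, for every countable abelian group
  $A$ there is a central extension of $G$ by $A$ whose pushout along
  every nontrivial character of $A$ has a simple full $C^*$-algebra
  with a unique trace. Every unitary representation of this extension
  without $A$-fixed vectors is tempered.
\end{abstract}

\title[Twists with simple full $C^*$-algebras]{Twists over nonamenable
  groups with simple full $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section*{Introduction}

Hulanicki's theorem says that a group is amenable exactly when its
full and reduced \cs-algebras agree \cite{Hul}. The purpose of this
paper is to show that the corresponding statement for twisted
\cs-algebras of discrete groups is false.

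Our setting is a central extension of countable discrete groups
\begin{equation}
  \label{eq:ext}\tag{\dag}
  \begin{tikzcd}[column sep=2cm]
    A \arrow[r,hook] & \Sigma \arrow[r,two heads] & G.
  \end{tikzcd}
\end{equation}
Ionescu, Kumjian, Renault, Sims and Williams study such extensions,
and their groupoid analogues, in \cite{IKRSW}. Each character
$\chi\in\hat A$ gives a pushout $\chi_*\Sigma$, which is a twist over
$G$. They show that $\cs(\Sigma)$ is the section algebra of an
upper-semicontinuous bundle over $\hat A$ whose fibres are the full
twisted algebras $\cs(G;\chi_*\Sigma)$ \cite[Proposition~3.6]{IKRSW}.
Each fibre has a regular representation
\begin{equation}
  \label{eq:reg}\tag{\ddag}
  \cs(G;\chi_*\Sigma)\longrightarrow \cs_r(G;\chi_*\Sigma),
\end{equation}
which is injective when $G$ is amenable \cite{ZM}. For $\chi=1$ the
converse holds because of the trivial representation. A nontrivial
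twist has no substitute for that representation, and to our knowledge
the converse has remained open for discrete groups; see, for example,
\cite{Oml} and \cite{BEW}.

The closest earlier result is due to Buss, Echterhoff and Willett
\cite[\S5]{BEW}. They showed that the converse fails for the connected
group $\mathrm{PSL}_2(\C)$, twisted by its double cover. That example
does not pass to lattices: a discrete example cannot contain a
nonabelian free subgroup (Proposition~\ref{prop:free}). In other
directions, Willett found a nonamenable \'etale groupoid whose full
and reduced \cs-algebras agree \cite{Wil}, and Matsumura proved that
this cannot happen for the transformation groupoid of an exact
discrete group acting on a compact space \cite{Mat}. See \cite{AD} for
a survey.

In Theorem~\ref{thm:main} we prove that for every countable abelian
group $A$ there is an extension \eqref{eq:ext} in which $G$ is an
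infinite torsion-free group with property~(T), and \emph{the full
  algebra $\cs(G;\chi_*\Sigma)$ is simple with a unique trace for
  every $\chi\ne1$}. Thus \eqref{eq:reg} is injective at every point
of $\hat A$ except the one where Hulanicki's theorem forbids it.

The idea is to force norm estimates by adding relations. Certain
signed sums of $N$ words of bounded length have norm at most
$N^{1/2+\epsilon}$ in \emph{every} unitary representation of a free
group. This is the mechanism behind the Rudin--Shapiro polynomials
\cite{Rud} and the forrelation forms of \cite{AA}. We identify the
elements of a large subset of a hyperbolic group with the words of
such a sum, using a random bijection, and we let the twist supply the
signs. The main work is Theorem~\ref{thm:product}, which shows that
these relations leave the group hyperbolic and aspherical, so that the
process can be repeated.

Limits of hyperbolic quotients go back to Gromov \cite{Gro87} and
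Ol'shanskii \cite{Ols}. Our count of relators by multiplicity is
modelled on the treatment of random quotients by Gromov \cite{Gro93}
and Ollivier \cite{Oll04}. Their theorems do not apply here, because
our relators are not independent and their number is exactly the
critical square root of the number of possible relators. We also rely
on the canonical representatives of Rips and Sela \cite{RS} and on the
Green metric (see \cite{BHM}).

Section~\ref{sec:appl} contains some consequences. One group $G$ works
for all $A$ (Corollary~\ref{cor:universal}). Every unitary
representation of $\Sigma$ without $A$-fixed vectors is tempered
(Corollary~\ref{cor:tempered}). Finally, $G$ has a nonamenable action
on the compact operators with simple full crossed product
(Corollary~\ref{cor:action}).

\section{Extensions of aspherical groups}
\label{sec:ext}

We fix a countable abelian group $A$, written multiplicatively.
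Logarithms are to base~$2$, and $\|\cdot\|_r$ denotes the norm in the
regular representation of a group.

Consider an extension \eqref{eq:ext} and a character $\chi\in\hat A$.
A \emph{$\chi$-representation} is a unitary representation of $\Sigma$
in which each $z\in A$ acts as the scalar $\chi(z)$. For
$a\in\C[\Sigma]$, let $\|a\|_\chi$ be the supremum of the norms of $a$
in all $\chi$-representations, and let $\|a\|_{\chi,r}$ be its norm in
the representation induced from $\chi$. The corresponding Hausdorff
completions are $\cs(G;\chi_*\Sigma)$ and $\cs_r(G;\chi_*\Sigma)$.
(The other convention for twists interchanges $\chi$ and $\bar\chi$,
which does not affect our results.)

Choose a section $g\mapsto\tilde g$ with $\tilde 1=1$, and put
\[
  a_\chi(g)=\sum_{z\in A}a(z\tilde g)\chi(z)
  \quad\text{and}\quad
  a^\flat(g)=\sum_{z\in A}|a(z\tilde g)|.
\]
Then $\tau_\chi(a)=a_\chi(1)$ defines a faithful tracial state on
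$\cs_r(G;\chi_*\Sigma)$. We have $\tau_\chi(a^*a)=\|a_\chi\|_2^2$,
$(ab)^\flat\le a^\flat*b^\flat$, and
\begin{equation}
  \label{eq:norms}
  \|a\|_r=\sup_{\chi}\|a\|_{\chi,r},\qquad
  \|a\|_{\chi,r}\le\bigl\|\,|a_\chi|\,\bigr\|_r\le\|a^\flat\|_r.
\end{equation}
A \emph{quotient} of \eqref{eq:ext} is a central extension $\Sigma'$
of a group $G'$ by $A$, with a surjection $\Sigma\to\Sigma'$ that is
the identity on $A$. We use the same symbol for an element and its
image. The seminorms $\|\cdot\|_\chi$ cannot increase on passing to a
quotient.

\begin{definition}
  A group $G$ is \emph{admissible} if it is infinite and hyperbolic,
  has property~(T), and has a finite presentation
  $\langle S\mid R\rangle$ whose presentation complex is aspherical.
  We always take the relators to be cyclically reduced, and we write
  $|g|$ for word length with respect to $S$.
\end{definition}

\begin{example}
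  \label{ex:start}
  Random groups at a density strictly between $1/3$ and $1/2$ provide
  admissible groups; see \cite{Gro93,Oll04} for hyperbolicity and
  asphericity, and \cite{Zuk,KK} for property~(T).
\end{example}

An admissible group is torsion-free and nonelementary. We use the
following known facts about such hyperbolic groups.
\begin{itemize}
\item[(RD)] There is a polynomial $p$ such that
  $\|f\|_r\le p(k)\|f\|_2$ whenever $f$ is supported in the ball of
  radius $k$ \cite{Jol,dlH}.
\item[(P)] If $f\in\C[G]$, $f(1)=0$ and $\epsilon>0$, then there are
  $g_1,\dots,g_k\in G$ with
  $\|\frac1k\sum_j g_jfg_j^{-1}\|_r<\epsilon$ \cite{dlH}.
\item[(An)] Let $f\ge0$ be symmetric, finitely supported and positive
  on $S$, with $\|f\|_r<1\le\|f\|_1$. Then the Green function
  $\Gamma=\sum_{k\ge0}f^{*k}$ satisfies
  $\Gamma(gh)\le C\,\Gamma(g)\Gamma(h)$, for some constant $C$,
  whenever $|gh|=|g|+|h|$. This is Ancona's inequality
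  \cite{Anc,Gou}.
\item[(RS)] There is a constant $\lambda\ge1$, and for each $K$ a
  constant $L_0$, with the following property. Given at most $K$
  triples with $g_1g_2g_3=1$, there is a section $\theta:G\to F(S)$
  with $\theta(g^{-1})=\theta(g)^{-1}$ such that
  $\theta(g_1)\theta(g_2)\theta(g_3)$ is a product of at most $L_0$
  conjugates of elements of $R^{\pm1}$ for each of the given triples.
  Moreover every $\theta(g)$ is a $(\lambda,\lambda)$-quasigeodesic
  word of length at most $\lambda|g|$. These are the canonical
  representatives of \cite[Theorem~4.2]{RS}; for uniform
  quasigeodesicity see \cite[\S3]{Dah} and \cite[\S9]{DG}.
\end{itemize}

Asphericity allows us to prescribe an extension freely on the
relators.

\begin{lemma}
  \label{lem:labels}
  Let $\langle S\mid R\rangle$ be an aspherical presentation of $G$
  and let $\eta:R\to A$ be any function. The group generated by $A$
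  and $S$, subject to $A$ being central and $r=\eta(r)$ for $r\in R$,
  is a central extension of $G$ by $A$. Every central extension of $G$
  by $A$ arises in this way.
\end{lemma}
\begin{proof}
  Write $G=F/N$ with $F=F(S)$. By asphericity, $N/[N,N]$ is the free
  $\Z G$-module on $R$. So $N/[F,N]$ is the free abelian group on $R$,
  and $\eta$ extends to it. The group in the statement is the pushout
  of $N/[F,N]\to F/[F,N]\to G$ along $\eta$. For the last assertion,
  lift the generators and evaluate the relators.
\end{proof}

We will count elements using length functions adapted to a given
element of the group algebra.

\begin{definition}
  \label{def:gauge}
  A \emph{gauge} on $G$ is a symmetric subadditive function
  $\nu:G\to[0,\infty)$ such that, for some constant $c$,
  \begin{enumerate}
  \item $c^{-1}|g|-c\le\nu(g)\le c|g|$ for all $g$;
  \item $\nu(g)+\nu(h)\le\nu(gh)+c$ whenever $|gh|=|g|+|h|$; and
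  \item $\#\{g:\nu(g)\le t\}=2^{t+o(t)}$ as $t\to\infty$.
  \end{enumerate}
  We list $G$ in order of increasing $\nu$, and write $B(N)$ for the
  set of its first $N$ elements. By (c), $\nu\le(1+o(1))\log N$ on
  $B(N)$.
\end{definition}

\begin{lemma}
  \label{lem:green}
  Let $G$ be admissible, and let $f_0\ge0$ be symmetric and finitely
  supported with $\|f_0\|_r<1$. There are a gauge and an integer
  $C\ge1$ such that, for all $n,N\ge1$, the function $f_0^{*n}$ is
  supported in $B(2^{Cn})$ and is at most $CN^{-1/2}$ outside $B(N)$.
\end{lemma}
\begin{proof}
  Since $G$ is not amenable, we can enlarge $f_0$ to a function $f$ as
  in (An). Its Green function $\Gamma$ is strictly positive, positive
  definite and square summable. It decays exponentially in $|g|$
  because $f^{*k}\le\|f\|_r^k$. Decomposing paths at their first visit
  to $g$ gives $\Gamma(g)\Gamma(h)\le\Gamma(1)\Gamma(gh)$. Hence
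  $d=\log(\Gamma(1)/\Gamma)$ is nonnegative, symmetric and
  subadditive, and it satisfies (a) and, by (An), (b).

  Let $V_t=\{g:d(g)\le t\}$. Cut a geodesic word for $g\in V_{t+t'}$
  after its last prefix in $V_t$. By (b) we obtain
  $V_{t+t'}\subset V_tV_{t'+c'}$ for a constant $c'$. So
  $t\mapsto\log\#V_{t+c'}$ is subadditive, and
  $h=\lim t^{-1}\log\#V_t$ exists. It is positive because $G$ has
  exponential growth. Then $\nu=hd$ is a gauge. As $\Gamma$ is a
  decreasing function of $\nu$, we have
  $f_0^{*n}\le\Gamma\le\|\Gamma\|_2N^{-1/2}$ outside $B(N)$. The
  assertion about supports follows from (a) and (c).
\end{proof}

\section{Product relations}
\label{sec:product}

We fix an admissible group $G=\langle S\mid R\rangle$, a gauge $\nu$,
an integer $s\ge2$ and a constant $D\ge1$. For a large integer $n$,
suppose that we are given integers $q_\phi$ and sets
$W_\phi\subset G$, indexed by $\phi\in\Phi$, such that
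\begin{equation}
  \label{eq:data}
  \begin{gathered}
    \#\Phi\le n^D,\qquad n/D\le\log q_\phi\le Dn,\\
    W_\phi\subset B(q_\phi^{s+1}),\qquad
    \#W_\phi\ge\tfrac12q_\phi^{s+1}.
  \end{gathered}
\end{equation}
The sets $W_\phi$ may overlap. Let $\I_\phi$ consist of the
\emph{indices} $i=(\phi,u_0,\dots,u_s)$ for which $(u_0,\dots,u_s)$ is
among the first $\#W_\phi$ elements of $\{1,\dots,q_\phi\}^{s+1}$ in
lexicographic order. Let $\I=\bigcup_\phi\I_\phi$. We call
$b=(\phi,u_0)$ the \emph{block} of $i$, and associate to $i$ the word
\[
  x_i=x_{b,1,u_1}x_{b,2,u_2}\cdots x_{b,s,u_s}
\]
in new generators. Let $X$ be the set of new generators that occur.
Words from different blocks have no generator in common, and two
different words from one block have at most $s-1$ in common.

\begin{thm}[Product Relations]
  \label{thm:product}
  Let $\Delta\subset G$ be finite. For all sufficiently large $n$ and
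  all data satisfying \eqref{eq:data}, there are bijections
  $i\mapsto w_i$ from $\I_\phi$ to $W_\phi$ such that the presentation
  \begin{equation}
    \label{eq:pres}
    G^+=\langle\, S,X\mid R,\ r_i=w_i^{-1}x_i\ (i\in\I)\,\rangle
  \end{equation}
  is aspherical, $G^+$ is hyperbolic, and $G\to G^+$ is injective on
  $\Delta$.
\end{thm}

Here any word for $w_i$ may be used; the choice does not affect the
homotopy type of the presentation complex.

The proof involves an integer $K$, which is chosen at the end and does
not depend on $n$. Terms $O(1)$ and $o(n)$ may depend on $K$, but the
constants $C_0,C_1,C_2$ do not. None of these depends on the data
\eqref{eq:data}.

\subsection{The coarse presentation}
Let $\ell$ be a fixed integer multiple of $n$, large enough that
$|w|\le\ell$ and $\log q_\phi\le\ell$ for all $\phi$ and all
$w\in W_\phi$. Let $T_0$ contain one symbol for each $g\in G$ with
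$|g|\le\ell$, and let $T=T_0\sqcup X$. The \emph{triangular relators}
are the words of length at most three in $T_0^{\pm1}$ that are trivial
in $G$. By Lemma~\ref{lem:dehn}, they give a presentation of
$P=G*F(X)$ on the generators $T$ in which
\begin{equation}
  \label{eq:dehn}
  \Area(v)\le C_0|v|_T
\end{equation}
for every trivial word $v$, where $|v|_T$ is the number of letters of
$v$. Adding the relators $r_i$, with $w_i$ regarded as one letter, we
obtain the \emph{coarse presentation} of $G^+$. Its relators have
length at most $s+1$. We also use the weighted length $\|v\|$, in
which a letter $g\in T_0$ counts $|g|$ and a letter of $X$ counts
$\ell$. Thus $\|v\|\le\ell|v|_T$.

Let $Y\subset Y^+$ be the complexes of $\langle S,X\mid R\rangle$ and
of \eqref{eq:pres}, and let $Z$ be the complex of the coarse
presentation. By Whitehead's theorem, $\Pi=\pi_2(Y^+,Y)$ is the free
crossed $P$-module on symbols $[i]$ with boundaries $r_i\in P$. (See
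\cite{HMS} for crossed modules and for the pictures used below.) A
product of conjugates of relators and their inverses, in either
presentation of $G^+$, has a \emph{class} in $\Pi$: replace each
factor $gr_i^{\pm1}g^{-1}$ by ${}^g[i]^{\pm1}$ and omit the other
factors. By freeness, the class depends only on the element that the
product represents in the second homotopy group of the presentation
complex relative to its $1$-skeleton.

Since $Y$ is aspherical, $\pi_2(Y^+)$ is the kernel of $\Pi\to P$.
Every element of this kernel is the class of an element of $\pi_2(Z)$.
Indeed, it lifts to a product in $F(T)$ that is trivial in $P$, and
appending conjugates of triangular relators makes that product trivial
in $F(T)$.

\subsection{The choice of bijections}
Let $\lambda$ be as in (RS). Fix a geodesic $[1,g]$ for each $g\in G$.
Choose $\rho$ so that every $(\lambda,\lambda)$-quasigeodesic from $1$
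to $g$ stays within $\rho$ of $[1,g]$. A \emph{factor} of $g$ is an
element $p^{-1}p'$ with $p$ and $p'$ within $\rho$ of $[1,g]$. Every
subword of a $(\lambda,\lambda)$-quasigeodesic word for $g$ represents
a factor of $g$, as does its inverse.

Fix an integer $M$. A \emph{program} is a sequence of at most $M$
elements of $G$ of length at most $\lambda\ell$, each of which is
either marked \emph{fresh}, or has the form $h^kh'$ where $h$ and $h'$
are factors of earlier terms and $0\le k\le\lambda\ell$. In
particular, the product of two earlier terms has this form. The
\emph{cost} of a program is the sum of $\nu$ over its fresh terms.
Given its predecessors, a term that is not fresh has only polynomially
many possible values as a function of $n$. By
Definition~\ref{def:gauge}(c), there are therefore at most
$2^{t+o(n)}$ programs of cost at most $t$, uniformly in $t$.

Give each index, block and new generator belonging to $\phi$ the
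weight $\wt=\log q_\phi$. For $I\subset\I$, define
\begin{itemize}
\item $\alpha(I)$ to be the total weight of the indices in $I$;
\item $\beta(I)$ to be the total weight of the distinct blocks and the
  distinct new generators that occur for indices in $I$; and
\item $\kappa(I)$ to be the least cost of a program having every $w_i$
  with $i\in I$ among its terms.
\end{itemize}

\begin{lemma}
  \label{lem:random}
  Fix $K\le M$ and $\epsilon>0$. For large $n$ the bijections can be
  chosen so that
  \begin{equation}
    \label{eq:generic}
    \kappa(I)+\beta(I)\ge(s+1)\alpha(I)-\epsilon n
    \quad\text{whenever }\#I\le K.
  \end{equation}
\end{lemma}
\begin{proof}
  Choose the bijections independently and uniformly at random. The
  \emph{shape} of a tuple of at most $K$ distinct indices records the
  $\phi$ to which each belongs, and which of their blocks and new
  generators coincide. There are polynomially many shapes. A shape
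  determines $\alpha$ and $\beta$, and at most $2^\beta$ tuples have
  that shape.

  If \eqref{eq:generic} fails for such a tuple, then its elements
  $w_i$ form one of at most $2^{(s+1)\alpha-\beta-\epsilon n+o(n)}$
  tuples in $G$. The probability that a given tuple of indices is sent
  to a given tuple in $G$ is at most
  $\prod_i(\#W_{\phi(i)}-K)^{-1}\le4^K2^{-(s+1)\alpha}$. So
  \eqref{eq:generic} fails with probability at most
  $2^{-\epsilon n+o(n)}$.
\end{proof}

\subsection{Small pictures}
Recall that a picture over a presentation consists of disjoint discs
labelled by relators or their inverses, inside a larger disc labelled
by a boundary word, together with disjoint labelled arcs that pair off
all the letters. Closed arcs may also occur, and play no role here. We
call discs labelled by $R^{\pm1}$ \emph{old}, and those labelled by
some $r_i^{\pm1}$ \emph{new}. A section $\theta$ as in (RS) defines a
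homomorphism $\theta:F(T)\to F(S\sqcup X)$ fixing $X$.

\begin{lemma}
  \label{lem:picture}
  There is a constant $C_1$, and for each $K$ a constant $L$, such
  that for large $n$ the bijections can be chosen with the following
  property. Suppose that $v\in F(T)$ is written as a product, with
  class $\xi\in\Pi$, of at most $K$ conjugates of relators of the
  coarse presentation and their inverses. Then for some $\theta$ as in
  \textnormal{(RS)} there is a picture over
  \[
    \langle\, S,X\mid R,\ \theta(w_i)^{-1}x_i\ (i\in\I)\,\rangle
  \]
  with boundary word $\theta(v)$ and class $\xi$, having at most $L$
  old discs and at most $C_1\|v\|/\ell$ new discs.
\end{lemma}
\begin{proof}
  Apply (RS) to the triangular relators in the given product, and
  apply $\theta$ to that product. We obtain a picture of class $\xi$
  with at most $L=KL_0$ old discs and at most $K$ new discs, whose
  boundary word is the reduced form of $\theta(v)$.

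  If an arc joins the same position of two discs with the same index
  $i$, then these discs have opposite signs and form a cancelling
  pair. We remove such pairs until none is left. This changes neither
  the class nor the boundary word. Let $m_i$ be the number of
  remaining discs with index $i$. Put
  \[
    m=\sum_im_i,\qquad I_j=\{i:m_i\ge j\},\qquad
    \Lambda=\sum_im_i\wt(i)=\sum_{j=1}^K\alpha(I_j).
  \]
  We estimate $\sum_j\beta(I_j)$ and $\sum_j\kappa(I_j)$ in turn.

  \smallskip\noindent\emph{Step 1: the new generators.}
  For $x\in X$, let $m(x)$ and $\mu(x)$ be the sum and the maximum of
  the $m_i$ over the indices whose words contain $x$. Let
  $\partial(x)$ count the occurrences of $x^{\pm1}$ in the boundary
  word. No arc labelled $x$ joins two discs with the same index, so
  \[
    2\mu(x)\le m(x)+\partial(x).
  \]
  For a block $b$, let $m(b)$ and $\mu(b)$ be the sum and the maximum
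  of the $m_i$ in that block, and let $\partial(b)$ be the sum of
  $\partial(x)$ over its generators. Choose an index attaining
  $\mu(b)$. Its discs carry $s\mu(b)$ letters from $X^{\pm1}$. Any
  other disc from the block is joined to at most $s-1$ of them, and
  discs from other blocks are joined to none. Hence
  $s\mu(b)\le(s-1)(m(b)-\mu(b))+\partial(b)$, which gives
  \[
    \mu(b)\le\Bigl(\frac12-\frac1{4s}\Bigr)m(b)+\partial(b).
  \]
  Now $\sum_j\beta(I_j)=\sum_x\mu(x)\wt(x)+\sum_b\mu(b)\wt(b)$, and
  all weights are at most $\ell$. Therefore
  \begin{equation}
    \label{eq:beta}
    \sum_j\beta(I_j)\le\Bigl(\frac{s+1}2-\frac1{4s}\Bigr)\Lambda+2\|v\|.
  \end{equation}

  \smallskip\noindent\emph{Step 2: bands.}
  The complement of the discs is a planar surface with at most $K+L+1$
  boundary circles. No arc ending on a disc is boundary parallel,
  because the relators are cyclically reduced. By Euler's formula
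  these arcs fall into $O(1)$ families of parallel arcs. Split the
  families wherever they pass the base point of a boundary circle. We
  obtain $O(1)$ \emph{bands}, each of which joins two strings of
  consecutive letters.

  List $I_1$ in order of decreasing $m_i$, so that each $I_j$ is an
  initial segment. Order the positions of the letters in the words
  $\theta(w_i)$, $i\in I_1$, first by index and then from left to
  right. A position in $\theta(w_i)$ occurs $m_i$ times in the
  picture. Call it \emph{copied} if one of its occurrences is joined
  to an occurrence of an earlier position, and \emph{fresh} otherwise.

  A band between new discs matches two intervals of positions by a
  translation or a reflection. The positions that it causes to be
  copied form at most two intervals. So we can cut the words
  $\theta(w_i)$ into $O(1)$ intervals, each of which is either fresh
  throughout or copied through a single band.

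  \smallskip\noindent\emph{Step 3: programs.}
  Run through these intervals in order. For each, record the element
  of $G$ that it represents, followed by the element represented by
  the prefix of $\theta(w_i)$ ending with it. Mark the elements that
  come from fresh intervals as fresh. We claim that this is a program,
  provided $M$ is large enough in terms of $K$ and $L$.

  The recorded prefixes are products of at most two earlier terms. Let
  $J$ be a copied interval, and let $J'$ be the interval from which it
  is copied. If $J'$ lies entirely before $J$, then it lies in an
  earlier word or in the prefix preceding $J$. So $J$ represents a
  factor of an earlier term. This covers every reflection, since each
  position of $J$ is matched with an earlier one. In the remaining
  case, $J$ overlaps $J'$ and is its translate by some $t>0$. Let $h$
  be the word on the $t$ positions just before $J$. Then the word on
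  $J$ is $h^kh'$ for a prefix $h'$ of $h$, and both $h$ and $h'$
  represent factors of the prefix preceding $J$. This proves the
  claim.

  Truncating the program after the indices in $I_j$ gives a bound for
  $\kappa(I_j)$. Thus $\sum_j\kappa(I_j)\le U$, where $U$ is the sum
  of $\nu$ over all occurrences of fresh intervals in the picture.

  \smallskip\noindent\emph{Step 4: the cost of the fresh intervals.}
  Cut the occurrences of fresh intervals into $O(1)$ pieces, each
  lying in one band. Each piece is joined to a partner with the same
  label up to inversion. The partners lie on the outer boundary, on
  old discs, or on new discs. Let $U'$ be the sum of $\nu$ over
  partners of the last kind. The boundary word has at most
  $\lambda\|v\|$ letters from $S^{\pm1}$, so subadditivity gives
  \[
    U\le U'+c\lambda\|v\|+O(1).
  \]
  An occurrence of a fresh position is not joined to an earlier
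  position. Nor is it joined to the same position, since there are no
  cancelling pairs. So the partners on new discs consist of copied
  positions. They are therefore disjoint from the fresh intervals, as
  well as from each other.

  Up to a change of constant, Definition~\ref{def:gauge}(b) holds for
  consecutive subwords of a $(\lambda,\lambda)$-quasigeodesic.
  Applying it $O(1)$ times and using \eqref{eq:data}, we get
  \[
    U+U'\le\sum_im_i\nu(w_i)+O(1)\le(s+1)\Lambda+o(n).
  \]
  Consequently
  \begin{equation}
    \label{eq:kappa}
    \sum_j\kappa(I_j)\le\frac{s+1}2\Lambda+c\lambda\|v\|+o(n).
  \end{equation}

  \smallskip\noindent\emph{Step 5: conclusion.}
  The number $M$ in Step~3 depends only on $K$ and $L$. So we may
  choose the bijections at the outset by Lemma~\ref{lem:random}, with
  this $M$ and with $\epsilon=1/(16sDK)$. Sum \eqref{eq:generic} over
  $I_1,\dots,I_K$ and compare with \eqref{eq:beta} and
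  \eqref{eq:kappa}. Since $\Lambda\ge mn/D$, we find
  \[
    \frac{mn}{4sD}\le\frac{\Lambda}{4s}
    \le(c\lambda+2)\|v\|+\frac{n}{16sD}+o(n).
  \]
  If $m\ge1$ and $n$ is large, then $m\le8sD(c\lambda+2)\|v\|/n$. As
  $\ell/n$ is fixed, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
  Choose the bijections as in Lemma~\ref{lem:picture}. We first find a
  constant $C_2$ such that, in the coarse presentation and for large
  $n$,
  \begin{equation}
    \label{eq:local}
    \Area(v)\le C_2|v|_T\quad\text{whenever }\Area(v)\le K.
  \end{equation}
  We may assume that $v$ is nonempty. By Lemma~\ref{lem:picture} and
  van Kampen's lemma, $\theta(v)$ bounds a van Kampen diagram with at
  most $L$ old faces and with $m\le C_1|v|_T$ new faces. Give its
  $S$-edges length $1/\ell$ and its $X$-edges length $1$. Every edge
  lies on a face or on the boundary. So for large $n$ the total length
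  of the $1$-skeleton is at most $\lambda|v|_T+(\lambda+s)m+1$.

  Choose a minimal subtree joining the base point of the diagram to
  the base points of the new faces. It is a union of at most $2m$
  segments between base points and branch points. Replace the label of
  each segment, of length $t$ say, by a word in $T$ with at most
  $2t+1$ letters that represents the same element of $P$. Walk around
  the tree, and insert the relator $r_i^{\pm1}$ on passing the base
  corner of each new face. The resulting word $v'$ equals $v$ in $P$,
  and it becomes freely trivial when the $m$ inserted relators are
  deleted. Its length is at most a constant multiple of $|v|_T$, with
  a constant independent of $K$. By \eqref{eq:dehn},
  $\Area(v)\le m+C_0(|v|_T+|v'|_T)$. This proves \eqref{eq:local}.

  Let $K_0$, $C'$ and $K_1$ be the constants that
  Proposition~\ref{prop:local} associates to $C_2$ and $s+1$. Fix
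  $K\ge\max(K_0,C',K_1)$. Then the coarse presentation satisfies
  $\Area(v)\le C'|v|_T$ for all trivial words, so $G^+$ is hyperbolic.

  The module $\pi_2(Z)$ is generated by elements of area at most $K$.
  Lemma~\ref{lem:picture}, with $v=1$, represents the class of each of
  them by a picture without new discs. So these classes are trivial,
  and $\pi_2(Y^+)=0$. Since $Y^+$ is two-dimensional, it is
  aspherical.

  Finally, suppose that $g\in\Delta^{-1}\Delta$ is trivial in $G^+$.
  For large $n$ it is a single letter of $T$, so it has area at most
  $C'\le K$. Also $C_1|g|/\ell<1$ for large $n$. The picture given by
  Lemma~\ref{lem:picture} then has no new discs, and $g=1$ in $G$.
\end{proof}

\begin{cor}
  \label{cor:quotient}
  In the situation of Theorem~\ref{thm:product}, assume that
  $\#\Delta\ge2$. Let $\Sigma$ be a central extension of $G$ by $A$
  with a section $g\mapsto\tilde g$, and let $\eta_i\in A$ be given
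  for $i\in\I$. Then $\Sigma$ has a quotient $\Sigma'$ over an
  admissible group $G'$ such that $G\to G'$ is injective on $\Delta$,
  and there are elements $y_{b,p,k}\in\Sigma'$ with
  \[
    \tilde w_i=\eta_i\,y_{b,1,u_1}\cdots y_{b,s,u_s}
    \quad\text{for all }i=(b,u_1,\dots,u_s)\in\I.
  \]
\end{cor}
\begin{proof}
  For each nonempty block $b$, put $t_{b,0}=t_{b,s}=1$ and
  $t_{b,p}=x_{b,1,1}\cdots x_{b,p,1}$ for $0<p<s$. Let
  $y_{b,p,k}=t_{b,p-1}x_{b,p,k}t_{b,p}^{-1}$. Then $y_{b,p,1}=1$ for
  $p<s$. The other $y_{b,p,k}$, together with the $t_{b,p}$ for
  $0<p<s$, form a basis of $F(X)$, and
  $x_i=y_{b,1,u_1}\cdots y_{b,s,u_s}$.

  Let $G'$ be the group presented by $S$ and these other $y_{b,p,k}$,
  with relators $R$ and the $r_i$. Then $Y^+$ is homotopy equivalent
  to the wedge of the complex of this presentation with some circles.
  So the presentation is aspherical, and $G'$ is hyperbolic because it
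  is a free factor of $G^+$.

  If $x_{b,p,k}$ occurs, then so does the index in $b$ with $u_p=k$
  and all other coordinates $1$, by our use of lexicographic order.
  The relators with these indices show that each $y_{b,p,k}$ lies in
  the image of $G$. Hence $G'$ is a quotient of $G$, and has
  property~(T). It is torsion-free and nontrivial, so it is infinite.
  By Lemma~\ref{lem:labels} we may keep the values in $A$ of the
  relators in $R$, and prescribe those of the $r_i$ so that the stated
  equations hold.
\end{proof}

\section{The Limit Extension}
\label{sec:limit}

The elements $\eta_i$ will be built from approximate Hadamard matrices
with entries in $A$. For such a matrix $H$, we write $\chi(H)$ for the
complex matrix obtained by applying $\chi$ to each entry.

\begin{lemma}
  \label{lem:hadamard}
  Let $\Omega\subset\hat A\setminus\{1\}$ be compact. For all large
  $q$ there is a $q\times q$ matrix $H_q$ with entries in $A$ such
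  that $\|\chi(H_q)\|\le\sqrt q\log q$ for all $\chi\in\Omega$.
\end{lemma}
\begin{proof}
  By compactness there is a finite set $E\subset A$ containing $1$ on
  which no $\chi\in\Omega$ is trivial. So there is $\delta<1$ such
  that the mean of each $\chi\in\Omega$ over $E$ has modulus at most
  $\delta$. For $k\in\Z/q\Z$, let $h(k)$ be a product of $q$ uniformly
  distributed elements of $E$, all choices being independent. Put
  $H_q(k,l)=h(k-l)$. Then $\|\chi(H_q)\|$ is the largest of the
  numbers $|\sum_k\chi(h(k))\omega^k|$ with $\omega^q=1$.

  Each of these sums has expectation of modulus at most $q\delta^q$.
  By Hoeffding's inequality, the probability that its modulus exceeds
  $\frac12\sqrt q\log q$ decays faster than any power of $q$. It is
  also a $q^2$-Lipschitz function of $\chi|_E$ in the supremum metric.
  A union bound over $\omega$ and over a $q^{-2}$-net of polynomial
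  size in $\Omega|_E$ completes the proof.
\end{proof}

The next result turns a bound in the regular representation into a
bound in all $\chi$-representations of a quotient.

\begin{prop}
  \label{prop:step}
  Let $\Sigma$ be a central extension of an admissible group $G$ by
  $A$. Let $\Delta\subset G$ be finite, let
  $\Omega\subset\hat A\setminus\{1\}$ be compact, and let
  $a\in\C[\Sigma]$ satisfy $\|a\|_r<1$. Then $\Sigma$ has a quotient
  $\Sigma'$ over an admissible group $G'$ such that $G\to G'$ is
  injective on $\Delta$, and $\|a\|_\chi<1$ in $\C[\Sigma']$ for all
  $\chi\in\Omega$.
\end{prop}
\begin{proof}
  We may assume that $\#\Delta\ge2$ and, replacing $a$ by $a^*a$, that
  $a$ is self-adjoint. Lift $S$ to $\Sigma$, and let $\tilde g$ be the
  value of a geodesic word for $g$. An element $z\tilde g$ in the
  support of $a^k$ has $|g|=O(k)$. By the linear isoperimetric
  inequality, $z$ is a product of $O(k)$ elements of a fixed finite
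  subset of $A$. Since $A$ is abelian, only polynomially many $z$
  occur. So (RD) and the Cauchy--Schwarz inequality give a polynomial
  $p$ with
  \[
    \|(a^k)^\flat\|_r\le p(k)\|a^k\|_2\le p(k)\|a\|_r^k.
  \]
  Fix $k$ so large that $d=4a^k$ satisfies $\|d^\flat\|_r<1$. It
  suffices to arrange that $\|d\|_\chi\le2$ for $\chi\in\Omega$.

  Apply Lemma~\ref{lem:green} to $f_0=d^\flat$, obtaining a gauge and
  an integer $C$. Put $s=2C$ and $N_j=2^{j(s+1)}$. For large $n$, let
  \[
    j_0=\Bigl\lfloor\frac{n}{2(s+1)}\Bigr\rfloor
    \quad\text{and}\quad
    j_1=\Bigl\lceil\frac{Cn}{s+1}\Bigr\rceil\le\frac n2.
  \]
  We have $(d^n)^\flat\le f_0^{*n}\le1$. So $d^n$ is supported over
  $B(N_{j_1})$, and its part over $B(N_{j_0})$ has $\ell^1$-norm at
  most $2^{n/2}$.

  For $j_0<j\le j_1$ and each of the polynomially many $z$ that occur,
  consider the function $g\mapsto d^n(z\tilde g)$ on
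  $B(N_j)\setminus B(N_{j-1})$. It is bounded by $CN_{j-1}^{-1/2}$.
  Divide by this bound, split into four nonnegative parts, and expand
  each in binary to $Cn$ places. The total $\ell^1$-norm of the
  resulting errors in $d^n$ tends to $0$ as $n\to\infty$. We are left
  with a linear combination of indicator functions of subsets of
  $B(N_j)$. If such a subset has fewer than $N_j/2$ elements, write
  its indicator function as that of $B(N_j)$ minus that of its
  complement. Altogether,
  \begin{equation}
    \label{eq:decomp}
    d^n=e+\sum_{\phi\in\Phi}c_\phi z_\phi\sum_{w\in W_\phi}\tilde w,
  \end{equation}
  where $\|e\|_1\le2^{n/2}+1$ and $z_\phi\in A$. Here each $q_\phi$ is
  one of the numbers $2^j\le2^{n/2}$, the data satisfy \eqref{eq:data}
  for some $D$ independent of $n$, and
  $|c_\phi|=O(q_\phi^{-(s+1)/2})$.

  Apply Corollary~\ref{cor:quotient} with
  \[
    \eta_i=H_q(u_1,u_2)H_q(u_2,u_3)\cdots H_q(u_{s-1},u_s)
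  \]
  for $i=(\phi,u_0,\dots,u_s)$, where $q=q_\phi$ and $H_q$ is as in
  Lemma~\ref{lem:hadamard}. Let $\pi$ be a $\chi$-representation of
  $\Sigma'$ on $\mathcal H$, with $\chi\in\Omega$.

  The set $\I_\phi$ is a disjoint union of at most $q+s$ boxes
  $\{b\}\times U_1\times\dots\times U_s$. For one such box, let $V_p$
  be the diagonal contraction on $\mathcal H^q$ whose $u$th entry is
  $\pi(y_{b,p,u})$ if $u\in U_p$ and is $0$ otherwise. Let
  $V:\mathcal H\to\mathcal H^q$ be the diagonal embedding, which has
  norm $\sqrt q$. The sum of $\pi(\tilde w_i)$ over the box equals
  \[
    V^*V_1\,\chi(H_q)\,V_2\,\chi(H_q)\cdots\chi(H_q)\,V_sV,
  \]
  so its norm is at most $q^{(s+1)/2}(\log q)^{s-1}$. By
  \eqref{eq:decomp}, $\|\pi(d^n)\|$ is at most $2^{n/2}$ times a fixed
  polynomial in $n$. For large $n$ this is at most $2^n$. Since $d$ is
  self-adjoint, $\|\pi(d)\|\le2$.
\end{proof}

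\begin{thm}
  \label{thm:main}
  Let $A$ be a countable abelian group. There are an infinite,
  finitely generated, torsion-free group $G$ with
  property~\textnormal{(T)} and a central extension $\Sigma$ of $G$ by
  $A$ such that, for every nontrivial $\chi\in\hat A$, the regular
  representation
  \[
    \cs(G;\chi_*\Sigma)\longrightarrow\cs_r(G;\chi_*\Sigma)
  \]
  is an isomorphism, and this \cs-algebra is simple and has a unique
  tracial state.
\end{thm}
\begin{proof}
  Let $G_0$ be admissible (Example~\ref{ex:start}) and let
  $\Sigma_0=A\times G_0$. Cover $\hat A\setminus\{1\}$ by countably
  many compact subsets. Enumerate the triples $(a,\Omega,\epsilon)$ in
  which $a\in\C[\Sigma_0]$ has Gaussian rational coefficients,
  $\Omega$ is one of these compact sets, and $\epsilon>0$ is rational.

  We build a sequence of quotients over admissible groups, two for
  each triple, and let $\Sigma\to G$ be their direct limit. Along the
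  way we maintain a growing finite set $\Delta$, which initially has
  two elements, and require every later quotient to be injective on
  it. Then $\Sigma$ is a central extension of $G$ by $A$. The group
  $G$ is a nontrivial torsion-free quotient of $G_0$, so it is
  infinite and has property~(T).

  Fix a triple, and work in the extension constructed so far. By
  \eqref{eq:norms} and (RD), there is a polynomial $p\ge1$ such that
  $d=(a^*a)^k$ satisfies
  $\|d\|_{\chi,r}\le p(k)\tau_\chi(d^2)^{1/2}$ for all $k$ and $\chi$.
  Fix $k$ with $2p(k)\le(1+\epsilon)^{2k}$. The function
  \[
    \psi(\chi)=p(k)\bigl(\tau_\chi(d^2)^{1/2}+\epsilon^{2k}\bigr)
  \]
  is continuous and strictly positive on $\hat A$. By the
  Stone--Weierstrass theorem there is $u\in\C[A]$ with
  $\frac12\le|\chi(u)|\psi(\chi)\le\frac34$ for all $\chi$. Then
  $\|ud\|_r<1$.

  Add $1$ and the image of the support of $d^2$ to $\Delta$. This
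  ensures that $\tau_\chi(d^2)$ keeps its value in all later quotients
  and in the limit. Now apply Proposition~\ref{prop:step} to $ud$. For
  $\chi\in\Omega$, the norms in the limit satisfy
  \[
    \|a\|_\chi^{2k}=\|d\|_\chi\le2\psi(\chi)
    \le2p(k)\bigl(\|a\|_{\chi,r}^{2k}+\epsilon^{2k}\bigr).
  \]
  Hence
  \begin{equation}
    \label{eq:equal}
    \|a\|_\chi\le(1+\epsilon)(\|a\|_{\chi,r}+\epsilon).
  \end{equation}

  For the second quotient, write $a=a_0+a_1$ in the extension just
  obtained, with $a_0$ supported on $A$ and $a_1$ supported off $A$.
  Apply (P) to $a_1^\flat$. By \eqref{eq:norms}, some average
  $\frac1l\sum_j\sigma_ja_1\sigma_j^{-1}$ has reduced norm less than
  $\epsilon$. Apply Proposition~\ref{prop:step} to $\epsilon^{-1}$
  times this average. For $\chi\in\Omega$, the element
  $\frac1l\sum_j\sigma_ja\sigma_j^{-1}$ is then within $\epsilon$ of
  the scalar $\chi(a_0)$ in $\cs(G;\chi_*\Sigma)$. Applying
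  $\tau_\chi$, we deduce that
  \begin{equation}
    \label{eq:dixmier}
    \Bigl\|\frac1l\sum_j\sigma_ja\sigma_j^{-1}-\tau_\chi(a)1\Bigr\|_\chi
    \le2\epsilon.
  \end{equation}

  Now fix $\chi\ne1$. Both \eqref{eq:equal} and \eqref{eq:dixmier}
  hold for a dense set of $a$ and for arbitrarily small $\epsilon$. By
  \eqref{eq:equal}, the regular representation is isometric. In
  particular $\tau_\chi$ is faithful on $\cs(G;\chi_*\Sigma)$. By
  \eqref{eq:dixmier}, $\tau_\chi(a)1$ lies in the closed convex hull
  of the unitary conjugates of $a$, for every $a$ in this algebra. So
  $\tau_\chi$ is its only tracial state, and a closed ideal containing
  a nonzero positive element contains $1$.
\end{proof}

\section{Applications and Examples}
\label{sec:appl}

\subsection{The bundle of an extension}
The pushout construction shows that the group in
Theorem~\ref{thm:main} need not depend on $A$.

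\begin{cor}
  \label{cor:universal}
  There is one group $G$ for which Theorem~\ref{thm:main} holds for
  every countable abelian group $A$. The group $H^2(G,\T)$ has a
  subgroup isomorphic to $\prod_{1}^{\infty}\T$, each nonzero element
  of which has a simple full twisted \cs-algebra.
\end{cor}
\begin{proof}
  Apply Theorem~\ref{thm:main} to $A_0=\bigoplus_1^\infty\Z$,
  obtaining $G$ and $\Sigma$. Given $A$, choose a surjection
  $f:A_0\to A$. If $\chi\in\hat A$ is nontrivial then so is
  $\chi\circ f$, and $\chi_*(f_*\Sigma)\cong(\chi\circ f)_*\Sigma$ by
  \cite[Corollary~1.6]{IKRSW}. So $f_*\Sigma$ is the required
  extension. The homomorphism $\chi\mapsto[\chi_*\Sigma]$ from
  $\hat A_0$ to $H^2(G,\T)$ is injective because $\cs(G)$ is not
  simple.
\end{proof}

\begin{cor}
  \label{cor:tempered}
  Let $\Sigma$ be as in Theorem~\ref{thm:main}. Every unitary
  representation of $\Sigma$ without nonzero $A$-fixed vectors is
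  weakly contained in the regular representation.
\end{cor}
\begin{proof}
  Let $a$ lie in the kernel of $\cs(\Sigma)\to\cs_r(\Sigma)$, and
  regard it as a section over $\hat A$ using
  \cite[Proposition~3.6]{IKRSW}. By \eqref{eq:norms} and
  Theorem~\ref{thm:main}, it vanishes at every $\chi\ne1$. Hence
  $(z-1)a=0$ for all $z\in A$. In any representation $\pi$, the range
  of $\pi(a)$ therefore consists of $A$-fixed vectors.
\end{proof}

\begin{example}
  Take $A=\{\pm1\}$. Then $\Sigma$ is given by a $2$-cocycle
  $\omega:G\times G\to\{\pm1\}$, and
  \[
    \cs(\Sigma)\cong\cs(G)\oplus\cs_r(G,\omega).
  \]
  Any two families of unitaries on nonzero Hilbert spaces satisfying
  $u_gu_h=\omega(g,h)u_{gh}$ generate canonically isomorphic
  \cs-algebras. This uniqueness property is familiar from the
  irrational rotation algebras, but here the algebra is not nuclear,
  since $G$ is not amenable.
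\end{example}

\subsection{Actions and subgroups}
We next obtain a discrete counterpart of the example in
\cite[\S5]{BEW}.

\begin{cor}
  \label{cor:action}
  There is a nonamenable action of a finitely generated group $G$ on
  the algebra $\mathcal K$ of compact operators whose full crossed
  product is simple, and hence equal to the reduced one.
\end{cor}
\begin{proof}
  Take $G$, $\Sigma$ and $\chi\ne1$ as in Theorem~\ref{thm:main}. Let
  $\pi$ be a $\bar\chi$-representation on a separable
  infinite-dimensional space, and let $g\in G$ act by
  $\operatorname{Ad}\pi(\tilde g)$. The covariant representations are,
  up to equivalence, those of the form
  $(\mathrm{id}\otimes1,\pi\otimes\pi')$ with $\pi'$ a
  $\chi$-representation. So the full crossed product is
  $\mathcal K\otimes\cs(G;\chi_*\Sigma)$, which is simple. The centre
  of $\mathcal K^{**}$ is $\C$ and $G$ is not amenable, so the action
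  is not amenable.
\end{proof}

The following standard observation explains why the examples cannot
be found among the more familiar nonamenable groups.

\begin{prop}
  \label{prop:free}
  If \eqref{eq:reg} is injective, then every subgroup of $G$ over
  which $\chi_*\Sigma$ splits is amenable. In particular, $G$ has no
  nonabelian free subgroup.
\end{prop}
\begin{proof}
  Induction of representations shows that the full twisted algebra of
  a subgroup embeds in $\cs(G;\chi_*\Sigma)$. The same is true of the
  reduced algebras. So injectivity of \eqref{eq:reg} passes to
  subgroups, and Hulanicki's theorem applies to those over which the
  twist splits. Every twist over a free group splits.
\end{proof}

\begin{remark}
  By Proposition~\ref{prop:free}, the conclusion of
  Theorem~\ref{thm:main} fails for each of the hyperbolic groups in
  the construction, and appears only in the limit. We make no claim
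  about exactness of the limit group.
\end{remark}

\appendix

\section{Uniform Isoperimetric Inequalities}
\label{sec:appendix}

We record two standard facts in the form used in
Section~\ref{sec:product}. What matters there is that the constants do
not depend on the number of generators.

\begin{lemma}
  \label{lem:dehn}
  Let $G$ be hyperbolic, with finite generating set $S$. There is a
  constant $C_0$ such that, for all large $\ell$ and every set $X$,
  the triangular relators present $G*F(X)$ and satisfy
  \eqref{eq:dehn}.
\end{lemma}
\begin{proof}
  Word length with respect to $T_0$ is $\lceil|g|/\ell\rceil$. So the
  corresponding Cayley graphs are hyperbolic with a constant
  independent of $\ell$. By \cite[Proposition~III.H.2.7]{BH}, a loop
  decomposes into linearly many loops of bounded length, with uniform
  constants. Given a loop of bounded length, join consecutive
  vertices to each other, and all vertices to the first one, by
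  $S$-geodesics. Mark points along these geodesics at intervals of
  about $\ell/4$. For large $\ell$, thinness of the resulting geodesic
  triangles gives a filling by boundedly many triangles whose vertices
  are at mutual distance at most $\ell$. This proves the lemma when
  $X$ is empty.

  In general, a word that is trivial in $G*F(X)$ can be emptied by
  repeatedly deleting subwords in $T_0$ that are trivial in $G$ and
  cancelling adjacent letters of $X^{\pm1}$. Each letter is deleted
  once, so the same constant works.
\end{proof}

We say that an element of $\pi_2$ of a presentation complex has
\emph{area at most $K$} if it is represented by a freely trivial
product of at most $K$ conjugates of relators and their inverses.

\begin{prop}
  \label{prop:local}
  For all $C$ and $m$ there are constants $K_0$, $C'$ and $K_1$ with
  the following property. Let $Z$ be the complex of a finite
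  presentation with relators of length at most $m$. Suppose that
  $\Area(v)\le C|v|$ for every trivial word $v$ of area at most $K_0$.
  Then
  \begin{enumerate}
  \item $\Area(v)\le C'|v|$ for every trivial word $v$; and
  \item $\pi_2(Z)$ is generated, as a module over $\pi_1(Z)$, by
    elements of area at most $K_1$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Part (a) is Gromov's local-to-global theorem \cite{Gro87}. Proofs
  with explicit constants are given in \cite{Pap} and, applied to
  diagrams of minimal area, in \cite{Oll07}.

  By (a), the Cayley graph is hyperbolic with a constant depending
  only on $C'$ and $m$ \cite[Theorem~III.H.2.9]{BH}. So its Rips
  complex $\mathcal R$ is contractible for a parameter $d\ge m$
  depending only on these \cite[Proposition~III.$\Gamma$.3.23]{BH}.
  Let $\tilde Z$ be the universal cover of $Z$. Define maps
  $f:\tilde Z\to\mathcal R^{(2)}$ and $f':\mathcal R^{(2)}\to\tilde Z$
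  that fix the vertices as follows. The map $f$ sends each edge to an
  edge or a vertex, and each $2$-cell to at most $m$ triangles. The
  map $f'$ sends each edge to a geodesic, and each triangle to a disc
  of area at most $3dC'$.

  Each edge $e$ of $\tilde Z$, together with $f'f(e)$, bounds a disc
  of area at most $2C'$. Choose one such disc for each edge. For a
  $2$-cell $t$, these discs combine with $t$ and $f'f(t)$ to form a
  sphere $\sigma_t$ of bounded area. If $z=\sum_tn_tt$ is a $2$-cycle,
  then $z-f'f(z)=\sum_tn_t\sigma_t$. Since $\mathcal R$ is
  contractible, $f(z)$ is a sum of boundaries of $3$-simplices, and
  $f'$ sends each of these to a sphere of area at most $12dC'$. Part
  (b) now follows from $\pi_2(Z)\cong H_2(\tilde Z)$.
\end{proof}

\end{document}
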